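# Random walks under moment conditions and the failure of the reverse Cheeger inequality on groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saloff-Coste and Zheng bounded the spectral profile of a random walk with a weak $\rho$-moment in terms of that of simple random walk. We determine exactly the functions $\rho$ for which their bound is sharp on all groups. These are also exactly the $\rho$ for which the return probability of simple random walk determines the fastest decay under a weak $\rho$-moment. For every $\rho$ we give two-sided bounds and show that both ends are attained. The main step is a construction of amenable groups with jointly prescribed $L^1$- and $L^2$-isoperimetric profiles. One of them has $\Lambda_1\asymp\Lambda_2\asymp(\log v)^{-1/3}$, which disproves the conjectured relation $\Lambda_2\simeq\Lambda_1^2$.

## 1. Introduction

### Notation

Throughout, $G$ and $H$ are infinite finitely generated groups and $|g|$ is word length. A *measure* is a symmetric probability measure. It is *lazy* if it has mass at least $1/2$ at $e$. We write $\mu$ for the step law of lazy simple random walk and $P_\phi$ for right convolution by $\phi$. Put
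$$\mathcal E_{p,\phi}(f)=\frac12\sum_{x,g}|f(xg)-f(x)|^p\phi(g),\qquad \Lambda_{p,\phi}(v)=\inf_{0<|\operatorname{supp}f|\le v}\frac{\mathcal E_{p,\phi}(f)}{\|f\|_p^p}.$$
The infimum may be restricted to $f\ge0$. We omit $p$ when $p=2$. Set $\Lambda_{p,G}=\Lambda_{p,\mu}$ and $\Phi_G(n)=\mu^{(2n)}(e)$.

The symbol $\asymp$ means equality up to constant factors. The symbols $\simeq$ and $\lesssim$ also allow constant factors in the argument. Cheeger's inequality reads
$$\tfrac12\Lambda_{1,\phi}^2\le\Lambda_{\phi}\le\Lambda_{1,\phi}.\tag{1}$$

A *gauge* is a continuous nondecreasing unbounded function $\rho:[0,\infty)\to[1,\infty)$, normalized by $\rho(0)=1$. An example is $\rho_\alpha(s)=(1+s)^\alpha$. A measure $\phi$ is *admissible* if $\phi(|g|\ge r)\le 2/\rho(r)$ for all $r$. This is the weak moment condition $W(\rho,\phi)\le2\rho(0)$ of [SZ]. As there, set
$$\widetilde\Lambda_{G,\rho}(v)=\sup_{\phi\text{ admissible}}\Lambda_\phi(v),\qquad \widetilde\Phi_{G,\rho}(n)=\inf_{\phi\text{ admissible}}\phi^{(2n)}(e).$$
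Let $X$ be a random variable with $\mathbb P(X>s)=1/\rho(s)$, and define
$$\Psi_p(\lambda)=\mathbb E\min(1,\lambda X^p)=p\lambda\int_0^{\lambda^{-1/p}}\frac{s^{p-1}\,ds}{\rho(s)}.$$

### Previous results

The main theorem of Saloff-Coste and Zheng [SZ, Theorem 1.7], which extends work of Bendikov and Saloff-Coste [BS1], states that
$$\widetilde\Lambda_{G,\rho}\lesssim\Psi_2(\Lambda_G).\tag{2}$$
It also gives $\widetilde\Lambda_{G,\rho}\simeq1/\rho(1/\Lambda_G)$ for a class of slowly varying gauges, all of which satisfy $\rho(t^2)=O(\rho(t))$. For $\rho_\alpha$ with $0<\alpha<2$, they show that (2) is sharp on polycyclic groups and on many wreath products.

They ask whether $\Phi_G$ determines $\widetilde\Phi_{G,\rho}$ [SZ, Problem 1.5], and whether $\Lambda_G$ determines $\widetilde\Lambda_{G,\rho_\alpha}$ [SZ, Remark 2.17]. They expect a negative answer to the second question. To my knowledge, no group was known on which (2) fails to be sharp.

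A related question of Pittet asks whether $\Lambda_G\simeq\Lambda_{1,G}^2$ for every $G$; see [H, Problem 1.2] and [SZ2]. It is recorded as a conjecture, for all $L^p$-profiles, in [CD]. Hutchcroft [H] obtained a positive answer under a diffusivity hypothesis. Brieussel and Zheng [BZ] realized a wide range of profiles, but their examples satisfy this relation.

### New results

**Theorem 1.** *For a gauge $\rho$ the following are equivalent.*

1. *$\widetilde\Lambda_{G,\rho}\simeq\Psi_2(\Lambda_G)$ for every $G$.*
2. *$\Lambda_G\simeq\Lambda_H$ implies $\widetilde\Lambda_{G,\rho}\simeq\widetilde\Lambda_{H,\rho}$.*
3. *$\Phi_G\simeq\Phi_H$ implies $\widetilde\Phi_{G,\rho}\simeq\widetilde\Phi_{H,\rho}$.*
4. *Either $\rho(t^2)=O(\rho(t))$, or $\int_0^\infty s\,ds/\rho(s)<\infty$.*

This solves [SZ, Problem 1.5(1)] for every gauge, with no regularity assumption on $\Phi_G$. The negative cases come from the next theorem.

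**Theorem 2.** *Let $F$ be an increasing homeomorphism of $[1,\infty)$ with $F(t)/t^{1/3}$ nonincreasing. Let $h:[1,\infty)\to[1,\infty)$ satisfy $h(1)=1$, with $h(r)/r$ nondecreasing and $h(r)/r^2$ nonincreasing. There is a 4-generated, residually finite, elementary amenable group $G$ with*
$$\Lambda_{1,G}(v)\asymp\frac1{F(\log v)},\qquad \Lambda_{G}(v)\asymp\frac1{h(F(\log v))}.$$
*Moreover,*
$$\widetilde\Lambda_{G,\rho}\asymp\min\{\Psi_1(\Lambda_{1,G}),\Psi_2(\Lambda_G)\}\tag{3}$$
*in each of the following cases:*

* *$h(r)=r$ or $h(r)=r^2$, and $\rho$ is any gauge. Then (3) is of order $\Psi_1(\Lambda_G)$ or $\Psi_2(\Lambda_G)$, respectively.*
* *$h(r)=r^\theta$ with $1\le\theta\le2$, and $\rho=\rho_\alpha$ with $0<\alpha\le2$.*

To describe what holds on all groups, let $R_G(v)$ be the least integer $r$ such that some measure $\nu$ supported in the ball of radius $r$ has $\Lambda_\nu(v)\ge1/16$.

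**Theorem 3.** *For every $G$ and every gauge $\rho$,*
$$\Psi_1(\Lambda_G)\lesssim\widetilde\Lambda_{G,\rho}\lesssim\min\{\Psi_1(\Lambda_{1,G}),\Psi_2(\Lambda_G)\}.\tag{4}$$
*If $\int_0^t ds/\rho(s)=O(t/\rho(t))$, for instance if $\rho$ is regularly varying of index in $[0,1)$, then*
$$\widetilde\Lambda_{G,\rho}\simeq1/\rho(R_G).$$

The upper bound in (4) can also be read off from (1) and [SZ, Theorem 2.13], and the lower bound extends the subordination argument of [BS2, SZ]. Theorem 2 shows that, for every gauge, both $\Psi_1(\Lambda_G)$ and $\Psi_2(\Lambda_G)$ are attained by groups with the same $\Lambda_G$.

For $0<a\le1/3$ and $a\le b\le2a$, let $G_{a,b}$ be the group of Theorem 2 with $F(t)=t^a$ and $h(r)=r^{b/a}$.

**Corollary 4.** *The group $G=G_{a,b}$ has*
$$\Lambda_{1,G}\asymp(\log v)^{-a},\qquad\Lambda_G\asymp(\log v)^{-b},\qquad\Phi_G\simeq\exp(-n^{1/(1+b)}).$$
*For $\alpha\in(0,2)\setminus\{1\}$ it has*
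$$\widetilde\Phi_{G,\rho_\alpha}\simeq\exp(-n^{1/(1+s)}),\qquad s=\max\{a\min(\alpha,1),\,b\alpha/2\}.$$
*In particular, $\Lambda_G\simeq\Lambda_{1,G}^2$ fails when $b<2a$, and the Følner function does not determine the return probability. Furthermore:*

1. *For each $\alpha\in(0,2)$, neither of $\Phi_G$ and $\widetilde\Phi_{G,\rho_\alpha}$ determines the other.*
2. *For $1<\alpha<2$ and $0<\alpha'<\alpha$, the function $\widetilde\Phi_{G,\rho_\alpha}$ does not determine $\widetilde\Phi_{G,\rho_{\alpha'}}$.*
3. *On the amenable group $G_{a,a}$, every measure $\phi$ with generating support and finite first moment has $\phi^{(2n)}(e)\simeq\Phi_G(n)$.*

Items 1 and 2 answer [SZ, Problem 1.5(3) and (2)] negatively. We do not determine which pairs $(a,b)$ occur when $a>1/3$.

**Idea of the construction.** On the lamplighter group over a cubic three-dimensional torus with $m$ points, the spectral gap has order $1/m$ [PR]. So does the Cheeger constant, as the set where one given lamp is off shows. That set is a fixed fraction of the group, which is too large to be useful for profiles. We therefore use noncommuting lamps that together generate a large expander, while every proper subfamily generates a much smaller group. We assemble these finite groups by a diagonal product, as in [BZ].

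## 2. Bounds valid on every group

Each $\Psi_p$ is continuous, concave and nondecreasing, with $\Psi_p(0)=0$. Hence $\Psi_p(C\lambda)\le C\Psi_p(\lambda)$ for $C\ge1$, and $\Psi_p(\lambda)\ge\lambda\Psi_p(1)$ for $\lambda\le1$. For $\rho=\rho_\alpha$ and $\lambda\le1$,
$$\Psi_p(\lambda)\asymp\begin{cases}\lambda^{\alpha/p}&\alpha<p,\\ \lambda\log(e/\lambda)&\alpha=p,\\ \lambda&\alpha>p.\end{cases}\tag{5}$$

Let $p\in\{1,2\}$ and $\|f\|_p=1$. Telescoping along a geodesic gives
$$\|f(\cdot\,g)-f\|_p^p\le C\min(1,|g|^p\mathcal E_{p,\mu}(f)).$$
Integrating in $g$, we obtain
$$\Lambda_{p,\phi}\le C\Lambda_{p,G}\sum_g|g|^p\phi(g)\quad\text{for every }\phi,\tag{6}$$
$$\mathcal E_{p,\phi}(f)\le C\Psi_p(\mathcal E_{p,\mu}(f))\quad\text{for admissible }\phi.\tag{7}$$

To build admissible measures, put $Y=\max(1,\lfloor X/4\rfloor)\ge X/8$ and $\varepsilon=1/(2\rho(4))$. Suppose that $\nu_r$, $r=1,2,\dots$, is supported in the ball of radius $4r$. Then $(1-\varepsilon)\delta_e+\varepsilon\,\mathbb E\nu_Y$ is admissible. Indeed, its mass on $\{|g|\ge r\}$ is at most $\varepsilon$ for $0<r\le4$, and at most $\mathbb P(X\ge r)$ for $r>4$. Therefore
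$$\widetilde\Lambda_{G,\rho}(v)\ge\varepsilon\Lambda_{\mathbb E\nu_Y}(v)\ge\varepsilon\,\mathbb E\Lambda_{\nu_Y}(v).\tag{8}$$

The next two lemmas are forms of the standard Nash method [C].

**Lemma 5.** *Let $n,v\ge1$. If $\phi$ is lazy, then*
$$\Lambda_{\phi^{(n)}}(v)\ge\tfrac18\min(1,n\Lambda_\phi(16v)).\tag{9}$$
*For every measure $\phi$,*
$$v^{-1}(1-\Lambda_\phi(v))^{2n}\le\phi^{(2n)}(e)\le2\max\{4/v,\ e^{-n\Lambda_\phi(v)/4}\}.\tag{10}$$

*Proof.* Let $\phi$ be lazy, so that $0\le P_\phi\le I$. Suppose $f\ge0$ and $\|f\|_2^2>4\|f\|_1^2/v$. The function $(f-\|f\|_1/v)_+$ has at most $v$ points in its support. Its squared norm is at least $\|f\|_2^2-2\|f\|_1^2/v\ge\|f\|_2^2/2$, and its energy is at most that of $f$. Thus
$$\|P_\phi f\|_2^2\le\|f\|_2^2-\mathcal E_\phi(f)\le(1-\Lambda_\phi(v)/2)\|f\|_2^2.$$
Iterating gives, for every summable $f\ge0$,
$$\|P_\phi^nf\|_2^2\le\max\{4\|f\|_1^2/v,\ e^{-n\Lambda_\phi(v)/2}\|f\|_2^2\}.\tag{11}$$

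Apply (11), with $16v$ in place of $v$, to a unit vector supported on at most $v$ points. We get $\langle P_\phi^nf,f\rangle\le\max\{1/2,e^{-n\Lambda_\phi(16v)/4}\}$, which implies (9).

For general $\phi$, let $\phi'=(\delta_e+\phi)/2$. Even return probabilities are nonincreasing, so the binomial formula gives $\phi^{(2n)}(e)\le2\phi'^{(2n)}(e)$. Now (11) for $\phi'$ and $f=\delta_e$ gives the upper bound in (10).

For the lower bound, let $f\ge0$ be a unit vector supported on at most $v$ points. Then
$$\langle P_\phi f,f\rangle^{2n}\le\langle P_\phi^{2n}f,f\rangle\le\|f\|_1^2\,\phi^{(2n)}(e)\le v\,\phi^{(2n)}(e).\qquad∎$$

**Lemma 6.** *Let $\omega:[1,\infty)\to(0,\infty)$ be continuous and nonincreasing with limit $0$, and let $t\omega(t)$ be nondecreasing. For large $n$ define $w(n)$ by $w=n\omega(w)$. If a family of measures satisfies $\sup_\phi\Lambda_\phi(v)\asymp\omega(\log v)$, then*
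$$\inf_\phi\phi^{(2n)}(e)\simeq e^{-w(n)}.$$
*For two such functions, $e^{-w_1}\simeq e^{-w_2}$ if and only if $\omega_1\asymp\omega_2$.*

*Proof.* The hypotheses give $\sqrt M\,w(n)\le w(Mn)\le Mw(n)$ for $M\ge1$. So constant factors in $w$ can be exchanged for constant factors in $n$. The first claim is now (10) with $v=e^{w(n)}$.

It also follows that $e^{-w_1}\simeq e^{-w_2}$ is equivalent to $w_1\asymp w_2$, and that $\omega_1\asymp\omega_2$ implies this. Conversely, if $w_1\asymp w_2$, then
$$\omega_1(w_1(n))=w_1(n)/n\asymp w_2(n)/n=\omega_2(w_2(n))\asymp\omega_2(w_1(n)).$$
Since $w_1(n+1)\le2w_1(n)$, this gives $\omega_1\asymp\omega_2$. ∎

**Proof of Theorem 3.** The upper bound in (4) follows from (7) and (1). The lower bound follows from (8) and (9) with $\nu_r=\mu^{(r)}$. Since $\Lambda_G(16v)>0$, inequality (9) also shows that $R=R_G(v)$ is finite. Clearly $R\ge1$.

If $\nu$ realizes $R$, then $(1-1/\rho(R))\delta_e+\nu/\rho(R)$ is admissible. Hence $\widetilde\Lambda_{G,\rho}(v)\ge1/(16\rho(R))$.

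Conversely, let $\phi$ be admissible and put $\phi'=(\delta_e+\phi)/2$. Suppose $\lambda=\Lambda_{\phi'}(16v)>0$, and take $n=\lceil1/\lambda\rceil\le2/\lambda$. By (9), $\Lambda_{\phi'^{(n)}}(v)\ge1/8$. The function $\min(1,|g|/R)$ is subadditive, so
$$\eta:=\phi'^{(n)}(|g|\ge R)\le n\Psi_1(1/R).$$
Move this mass to $e$. This lowers the energy of a nonnegative unit vector by at most $\eta$, and produces a measure supported in the ball of radius $R-1$. Minimality of $R$ forces $\eta>1/16$. Therefore
$$\Lambda_\phi(16v)=2\lambda\le64\,\Psi_1(1/R).$$
The hypothesis on $\rho$ says exactly that $\Psi_1(1/R)\le C/\rho(R)$. ∎

## 3. A family of finite groups

Constants in this section are absolute unless they carry a subscript. Let $\ell\ge8$ be a power of $2$, let $k\ge1$ be odd with $k(k+2)\le\ell$, and let $d\ge2$ be an integer. Put
$$T=\mathbb Z/\ell\times\mathbb Z/k\times\mathbb Z/(k+2),\qquad m=|T|,\qquad z=(\ell/2+1,1,1).$$
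Then $\ell\le m\le\ell^2$. The three moduli are pairwise coprime, so $z$ generates $T$. Let $T_0$ and $T_1$ be the sets of points with even and odd first coordinate. Adding $z$ exchanges them.

Consider matrices indexed by $T$ over $\mathbb F_5[t]/(t^{d+1})$, with matrix units $E_{x,y}$. Define
$$a_x=I+tE_{x,x+z},\qquad N=\langle a_x:x\in T\rangle,\qquad\Gamma=N\rtimes T,$$
where $ya_xy^{-1}=a_{x+y}$. We generate $\Gamma$ by $a_0$ and the standard generators $e_1,e_2,e_3$ of $T$. Groups like $N$ appear in [EJ, KO].

Each $a_x$ has order $5$. The elements $a_x$ and $a_y$ commute unless $y-x=\pm z$, and $\langle a_x,a_{x+z}\rangle$ is the Heisenberg group of order $125$. In particular, the subgroups
$$A_i(U)=\langle a_x:x\in U\cap T_i\rangle\qquad(U\subset T,\ i=0,1)$$
are abelian. Write $A_i=A_i(T)$.

**Lemma 7.** *We have $5^{md/2}\le|N|\le5^{md}$. For every integer $s\ge1$ there is $Z\subset T$ with $|Z|=\lceil m/s\rceil$ such that*
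$$|\langle a_x:x\notin Z+y\rangle|\le5^{ms}\quad\text{for all }y\in T.$$

*Proof.* Every element of $N$ has the form
$$I+\sum_{r=1}^d\sum_{x\in T}c_{x,r}t^rE_{x,x+rz},\qquad c_{x,r}\in\mathbb F_5.$$
This gives the upper bound.

If none of $r,r',r+r'$ is divisible by $m$, then
$$[I+t^rE_{x,x+rz},\ I+t^{r'}E_{x+rz,x+(r+r')z}]=I+t^{r+r'}E_{x,x+(r+r')z}.$$
By induction, using $r'\in\{1,2\}$, the group $N$ contains $I+t^rE_{x,x+rz}$ whenever $m\nmid r$. For each such $r\le d$, the elements of $N$ congruent to $I$ modulo $t^r$ take $5^m$ values modulo $t^{r+1}$. There are at least $d/2$ such $r$, which gives the lower bound.

Finally, let $Z=\{jsz:0\le js<m\}$. Every progression $x,x+z,\dots,x+(s-1)z$ meets $Z+y$. So any product of $s$ matrices $E_{x,x+z}$ with $x\notin Z+y$ vanishes. On the subgroup in question, $c_{x,r}=0$ for all $r\ge s$. ∎

Let $N$ act on complex $\ell^2(N)$ by right translation. For a subgroup $A$, let $\Pi_A$ be the orthogonal projection onto its fixed vectors. Unmarked norms are $\ell^2$-norms.

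**Lemma 8.** *If $f\in\ell^2(N)$ and $|\operatorname{supp}f|\le|N|/2$, then*
$$\|f\|^2\le C\big(\|f-\Pi_{A_0}f\|^2+\|f-\Pi_{A_1}f\|^2\big).$$

*Proof.* The first step is the angle argument of [FNW, EJ]. Put
$$Q_x=I-\Pi_{\langle a_x\rangle},\qquad\Delta=\sum_xQ_x,\qquad M=Q_x+Q_{x+z}.$$
Decompose $\ell^2(N)$ into irreducible representations of the Heisenberg group $\langle a_x,a_{x+z}\rangle$.

On a one-dimensional component, $M\in\{0,1,2\}$. On any other component, the two generators act on $\mathbb C^{\mathbb Z/5}$ as a shift and as multiplication by a nontrivial character. Their fixed lines are spanned by a constant function and a point mass, so the cosine of the angle between them is $5^{-1/2}$. Thus $M\ge1-5^{-1/2}$ there.

In all cases $M^2\ge(1-5^{-1/2})M$, that is,
$$Q_xQ_{x+z}+Q_{x+z}Q_x\ge-5^{-1/2}(Q_x+Q_{x+z}).$$
All other pairs $Q_x,Q_y$ commute and have positive semidefinite product. Summing gives $\Delta^2\ge(1-2/\sqrt5)\Delta\ge\Delta/10$. The kernel of $\Delta$ consists of the constants, so $\Delta\ge1/10$ on functions of mean zero.

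The second step is the detectability lemma [AALV], with the proof of [AAV]. Put
$$u=f-\Pi_Nf,\qquad u_0=\Pi_{A_0}u,\qquad u_1=\Pi_{A_1}u_0.$$
Pass from $u_0$ to $u_1$ by applying the projections $I-Q_y$, $y\in T_1$, one at a time. Let $\delta_y$ be the norm of the change at step $y$. By Pythagoras,
$$\sum_y\delta_y^2=\|u_0\|^2-\|u_1\|^2=\|u_0-u_1\|^2.$$

Fix $x\in T_0$, and follow the norm of $Q_x$ applied to the current vector. It starts at $0$. It does not increase at step $y$ if $Q_y$ commutes with $Q_x$, and otherwise it increases by at most $\delta_y$. Hence $\|Q_xu_1\|\le\delta_{x-z}+\delta_{x+z}$. Also $Q_yu_1=0$ for $y\in T_1$. Therefore
$$\|u_1\|^2\le10\langle\Delta u_1,u_1\rangle\le40\|u_0-u_1\|^2.$$

It follows that $\|u\|^2\le\|u-u_0\|^2+41\|u_0-u_1\|^2$. Here $\|u-u_0\|=\|f-\Pi_{A_0}f\|$, and
$$\|u_0-u_1\|\le\|f-\Pi_{A_0}f\|+\|f-\Pi_{A_1}f\|.$$
Finally, Cauchy–Schwarz and the support condition give $\|u\|^2\ge\|f\|^2/2$. ∎

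Index the characters of $T$ by $\xi=(j_1/\ell,j_2/k,j_3/(k+2))\in(-\frac12,\frac12]^3$. For a measure $\beta$ on $T$, put
$$\psi_\beta(\xi)=\sum_y(1-\cos2\pi\xi\cdot y)\beta(y),\qquad \Sigma(\beta)=\sum_{\xi\ne0,\ \psi_\beta(\xi)<1/6}\frac1{\psi_\beta(\xi)}.$$
For nonempty $W\subset T$, let $\zeta_W$ be the average of the uniform measures on $A_0(W)$ and $A_1(W)$. We view $\beta$ and $\zeta_W$ as measures on $\Gamma$.

**Lemma 9.** *The measure $\nu=(\beta+\zeta_W)/2$ satisfies*
$$\Lambda_\nu(|N|/2)\ge c\,\big(m/|W|+\Sigma(\beta)\big)^{-1}.$$

*Proof.* Put $D=6m/|W|+\Sigma(\beta)$, which we may assume finite. We first show that, for $\varphi:T\to\mathbb C$ and $U\subset T$ with $|U|=|W|$,
$$\|\varphi\|^2\le\frac{2m}{|W|}\sum_{x\in U}|\varphi(x)|^2+3D\,\mathcal E_\beta(\varphi).\tag{12}$$
Write $\varphi(x)=\sum_\xi c_\xi e^{2\pi i\xi\cdot x}$. Then $\|\varphi\|^2=m\sum|c_\xi|^2$ and $\mathcal E_\beta(\varphi)=m\sum\psi_\beta(\xi)|c_\xi|^2$. For $\xi\ne0$ we have $1/\psi_\beta(\xi)\le D$. So the nonzero frequencies contribute at most $D\mathcal E_\beta(\varphi)$ to $\|\varphi\|^2$.

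Let $w_\xi$ be the average of $e^{2\pi i\xi\cdot x}$ over $U$. Then $|w_\xi|\le1$ and $\sum|w_\xi|^2=m/|W|$. Hence $\sum_{\xi\ne0}|w_\xi|^2/\psi_\beta(\xi)\le D$. The average of $\varphi$ over $U$ is $c_0+\sum_{\xi\ne0}c_\xi w_\xi$. By Cauchy–Schwarz,
$$m|c_0|^2\le\frac{2m}{|W|}\sum_{x\in U}|\varphi(x)|^2+2D\,\mathcal E_\beta(\varphi).$$
This proves (12).

Now let $f$ be a function on $\Gamma$ with $|\operatorname{supp}f|\le|N|/2$. For $x\in T$, define $f_x\in\ell^2(N)$ by $f_x(g)=f(gx)$. Since $gx\,a_y=ga_{x+y}\,x$,
$$2\mathcal E_{\zeta_W}(f)=\sum_{x\in T}\sum_{i=0,1}\|f_x-\Pi_{A_i(x+W)}f_x\|^2.\tag{13}$$

Fix $i$. Choose an orthonormal basis $(b_j)$ of $\ell^2(N)$ consisting of joint eigenvectors of the abelian group $A_i$. Put $\varphi_j(x)=\langle f_x,b_j\rangle$, so that $\sum_j\mathcal E_\beta(\varphi_j)=\mathcal E_\beta(f)$.

Let $J$ index the basis vectors not fixed by $A_i$. For $j\in J$, choose $y_j\in T_i$ such that $a_{y_j}$ does not fix $b_j$. The projection $\Pi_{A_i(x+W)}$ is diagonal in this basis, and it kills $b_j$ when $x\in y_j-W$. By (13),
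$$\sum_{j\in J}\ \sum_{x\in y_j-W}|\varphi_j(x)|^2\le2\mathcal E_{\zeta_W}(f).$$
Apply (12) to $\varphi_j$ with $U=y_j-W$, and sum over $j\in J$. This gives
$$\sum_x\|f_x-\Pi_{A_i}f_x\|^2=\sum_{j\in J}\|\varphi_j\|^2\le CD\,\mathcal E_\nu(f).$$
Add the inequalities for $i=0,1$ and apply Lemma 8 to each $f_x$. ∎

**Proposition 10.** *There are measures $\nu_r,\nu_r'$ on $\Gamma$, supported in the ball of radius $4r$ for $r=1,2,\dots$, with the following properties. First,*
$$\Lambda_{\nu_r}(|N|/2)\ge c\min(1,\ r/m,\ r^2/\ell^2).\tag{14}$$
*Second, if $\rho=\rho_\alpha$ with $1<\alpha\le2$, then*
$$\Lambda_{\mathbb E\nu'_Y}(|N|/2)\ge c_\alpha\min(1/m,\ \Psi_2(\ell^{-2})).\tag{15}$$

*Proof.* Write $\xi=(\xi_1,\xi')$. If $\xi'\ne0$, then $|\xi'|\ge1/\ell$, so
$$\sum_{\xi_1}|\xi|^{-2}\le|\xi'|^{-2}+\pi\ell/|\xi'|\le5\ell/|\xi'|.$$
Also $\sum_{\xi'\ne0}1/|\xi'|\le C(k+2)^2$. Since $m\le\ell^2$, we obtain
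$$\sum_{\xi:\,\xi'\ne0}|\xi|^{-2}\le Cm,\qquad\sum_{\xi\ne0}|\xi|^{-2}\le C\ell^2.\tag{16}$$

Let $\beta_r$ be the law of $je_i$, with $i$ uniform in $\{1,2,3\}$ and $j$ independently uniform in $\{-r,\dots,r\}$. Then
$$\psi_{\beta_r}(\xi)\ge\tfrac16\min(1,r^2|\xi|^2).\tag{17}$$
To see this, treat each coordinate separately. If $r|\xi_i|\le1/2$, use $1-\cos2\pi j\xi_i\ge8j^2\xi_i^2$. Otherwise, the average of $\cos2\pi j\xi_i$ over $j$ has modulus at most $1/((2r+1)|\sin\pi\xi_i|)\le1/2$.

By (16) and (17), $\Sigma(\beta_r)\le C\ell^2/r^2$. Let $W_r$ consist of the first $\min(r,m)$ vertices of a Hamiltonian path in the torus $T$ starting at $0$. Each element of $A_i(W_r)$ has length at most $4r$: walk along the path, use at most two letters $a_0^{\pm1}$ at each vertex, and walk back. Lemma 9 gives (14) for $\nu_r=(\beta_r+\zeta_{W_r})/2$.

Next take $\nu_r'=(\beta_r+\zeta_{\{0\}})/2$ and $\beta=\mathbb E\beta_Y$. By (17), $\psi_\beta(\xi)\ge c\Psi_2(|\xi|^2)\ge c_\alpha|\xi|^2$. By (5),
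$$\Psi_2(j^2/\ell^2)\ge c_\alpha j^{\min(\alpha,3/2)}\Psi_2(\ell^{-2})\qquad(1\le j\le\ell/2).$$
Use this bound for the frequencies with $\xi'=0$, and (16) for the others. As $\alpha>1$, we get $\Sigma(\beta)\le C_\alpha(m+1/\Psi_2(\ell^{-2}))$. Lemma 9 with $W=\{0\}$ gives (15). ∎

## 4. Proof of Theorem 2

### The group

For $j\ge0$, put $L_j=F^{-1}(2^j)$ and $q_j=\sqrt{h(2^j)}$. The hypotheses give
$$L_{j+1}\ge8L_j,\qquad L_j\ge8^j,\qquad2^{j/2}\le q_j\le2^j,\qquad q_j\le q_{j+1}\le2q_j.$$
Let $\ell_j$ be the power of $2$ in $[8q_j,16q_j)$. Let $k_j$ be the largest odd integer with $k_j^2\le2^j/q_j$. Then
$$\frac{2^j}{3q_j}\le k_j(k_j+2)\le\frac{3\cdot2^j}{q_j}\le\ell_j.$$
Hence $m_j=\ell_jk_j(k_j+2)$ satisfies $2^j\le m_j\le48\cdot2^j$.

Put $d_j=1+\lceil2L_j/m_j\rceil$, and let $\Gamma_j=N_j\rtimes T^{(j)}$ be the group of Section 3 with parameters $\ell_j,k_j,d_j$. By Lemma 7,
$$2e^{L_j}\le|N_j|\le e^{CL_j}.\tag{18}$$

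For $x\in\mathbb Z^3$, let $\mathbf a_x\in\prod_jN_j$ be the element whose $j$-th coordinate is the generator indexed by the image of $x$ in $T^{(j)}$. Define
$$G=\langle\mathbf a_x:x\in\mathbb Z^3\rangle\rtimes\mathbb Z^3.$$
It is generated by $\mathbf a_0,e_1,e_2,e_3$. It maps onto each $\Gamma_j$, sending generators to generators. These maps and the projection to $\mathbb Z^3$ separate points, so $G$ is residually finite.

Let $D_R=\{1,\dots,R\}^3$. If $\ell_i\ge4R$, no two points of $D_R$ have first coordinates differing by $\pm(\ell_i/2+1)$ modulo $\ell_i$. So the elements $\mathbf a_x$, $x\in D_R$, commute in $N_i$. Their joint image in $\prod_{\ell_i\ge4R}N_i$ therefore generates an abelian group of order at most $5^{R^3}$.

Thus, if $K$ is generated by some of these elements and $K_i$ is its image in $N_i$, then
$$|K|\le5^{R^3}\prod_{i:\,\ell_i<4R}|K_i|.\tag{19}$$
The product is finite. In particular, $G$ is (locally finite)-by-$\mathbb Z^3$, and so it is elementary amenable.

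### Upper bound on $\Lambda_G$

Take $R=\ell_j/4$ and $K=\langle\mathbf a_x:x\in D_R\rangle$. By (18) and (19),
$$\log|K|\le CR^3+C\sum_{i<j}L_i\le CL_j.$$
Define $f(gx)=\prod_{i=1}^3\sin(\pi x_i/(R+1))$ for $g\in K$ and $x\in D_R$, and $f=0$ elsewhere. Since $gx\,\mathbf a_0=g\mathbf a_x\,x$, this function is invariant under right multiplication by $\mathbf a_0$. Its Rayleigh quotient is therefore $O(R^{-2})$. Hence
$$\Lambda_G(e^{CL_j})\le C/h(2^j).\tag{20}$$

### Upper bound on $\Lambda_{1,G}$

Now take $R=2^j$ and $\mathcal I=\{i>j:\ell_i<4R\}$. We discard a small fraction of the lamps so that all factors indexed by $\mathcal I$ become small.

For $i\in\mathcal I$ we have $2^{i/2}\le R$. Put $s_i=\lceil R^22^{-i/2}\rceil$, and let $Z_i\subset T^{(i)}$ be given by Lemma 7 with $s=s_i$. By averaging, we can translate $Z_i$ so that the proportion of $D_R$ mapping into it is at most $|Z_i|/m_i\le1/s_i+1/m_i$.

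Remove these points from $D_R$, for every $i\in\mathcal I$, and call the remaining set $D'$. Summing geometric series,
$$\frac{|D_R\setminus D'|}{|D_R|}\le\sum_{i:\,2^{i/2}\le R}\frac{2^{i/2}}{R^2}+\sum_{i>j}2^{-i}\le\frac CR.$$

Let $K=\langle\mathbf a_x:x\in D'\rangle$. By Lemma 7,
$$\sum_{i\in\mathcal I}\log|K_i|\le C\sum_{i\in\mathcal I}m_is_i\le CR^2\sum_{i:\,2^{i/2}\le R}2^{i/2}\le CR^3.$$
The indices $i\le j$ contribute at most $CL_j$. Since $R^3\le L_j$, inequality (19) gives $\log|K|\le CL_j$.

Let $\Omega=\{gx:g\in K,\ x\in D_R\}$. A point $gx\in\Omega$ can have a neighbor outside $\Omega$ only if $x\notin D'$ or $x$ lies on a face of $D_R$. Such points form a proportion $O(1/R)$ of $\Omega$. Testing with $\mathbf 1_\Omega$ gives
$$\Lambda_{1,G}(e^{CL_j})\le C2^{-j}.\tag{21}$$

### Lower bounds

Every measure on $\Gamma_j$ is the image of a measure on $G$ supported in a ball of the same radius: choose shortest lifts and symmetrize. The spectral profile of a lift is at least that of its image. Indeed, for $f$ on $G$, the function
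$$\bar f(\gamma)=\Big(\sum_{g\mapsto\gamma}|f(g)|^2\Big)^{1/2}$$
has the same norm and no larger support. By the triangle inequality it has no larger energy. So (14) and (15) hold on $G$, with $m=m_j$ and $\ell=\ell_j$, at all volumes $v\le e^{L_j}$.

Use (14) with $r=1$, and (6) with $p=2$. This gives
$$\Lambda_G(e^{L_j})\ge c/\ell_j^2\ge c/h(2^j).$$
Next use (14) with $r=m_j$, followed by (1) and by (6) with $p=1$. This gives
$$c\le\Lambda_{1,\nu_{m_j}}(e^{L_j})\le Cm_j\Lambda_{1,G}(e^{L_j}).$$
Since $L_{j+1}\ge8L_j$, the constant in $e^{CL_j}$ in (20) and (21) costs only a bounded shift of $j$. This proves both profile estimates in Theorem 2.

### The extremal profile

The upper bound in (3) is Theorem 3. If $h(r)=r$, then $\Lambda_{1,G}\asymp\Lambda_G$, and both sides of (4) have order $\Psi_1(\Lambda_G)$. This settles that case.

For the other cases, let $L_{j-1}<\log v\le L_j$, and write $m=m_j$ and $\ell=\ell_j$. Then $\Lambda_{1,G}(v)\asymp1/m$ and $\Lambda_G(v)\asymp\ell^{-2}$. By (8) and (14),
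$$\widetilde\Lambda_{G,\rho}(v)\ge c\,\mathbb E\min(1,\ Y/m,\ Y^2/\ell^2).\tag{22}$$
If $h(r)=r^2$, then $m\asymp\ell$, and the right side is at least $c\Psi_2(\ell^{-2})$ for every gauge.

It remains to treat $h(r)=r^\theta$ with $\theta<2$, and $\rho=\rho_\alpha$.

* If $\alpha<1$, the expectation in (22) is at least $\mathbb P(Y\ge m)\ge cm^{-\alpha}\asymp\Psi_1(1/m)$.
* If $\alpha=1$, it is at least $m^{-1}\int_\ell^m\mathbb P(Y>s)\,ds\ge cm^{-1}\log(m/\ell)$. This has order $\Psi_1(1/m)$, because $\ell\asymp m^{\theta/2}$.
* If $1<\alpha\le2$, use (8), (15) and $\Psi_1(1/m)\asymp1/m$.

This completes the proof. ∎

## 5. Proof of Theorem 1

We show that each of the four statements is equivalent to
$$\Psi_2(\lambda)\le C\Psi_1(\lambda)\qquad(0<\lambda\le1).\tag{$*$}$$

**Statement 4 is equivalent to $(*)$.** If $\rho(t^2)\le C\rho(t)$, then $\mathbb P(X^2>s)\le C\,\mathbb P(X>s)$, which gives $(*)$. If $\mathbb EX^2=2\int_0^\infty s\,ds/\rho(s)$ is finite, then $\Psi_2(\lambda)\le\lambda\,\mathbb EX^2\le C\Psi_1(\lambda)$.

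Conversely, assume $(*)$ with a fixed $C\ge1$, and assume $\mathbb EX^2=\infty$. Then $\Psi_2(\lambda)/\lambda\to\infty$ as $\lambda\to0$. Put $M=4C$. Splitting according to whether $X\le M$, we get, for small $\lambda$,
$$\Psi_1(M\lambda)\le M^2\lambda+\Psi_2(\lambda)\le2\Psi_2(\lambda)\le2C\Psi_1(\lambda).$$
Splitting according to whether $M\lambda X\le1$ now gives
$$\Psi_1(\lambda)\le\frac1{\rho(1/(M\lambda))}+\frac{\Psi_1(M\lambda)}M\le\frac1{\rho(1/(M\lambda))}+\frac{\Psi_1(\lambda)}2.$$
Taking $\lambda=t^{-2}$, we obtain
$$\frac1{\rho(t)}\le\Psi_2(t^{-2})\le\frac{2C}{\rho(t^2/M)}.$$
So $\rho(t^{3/2})\le2C\rho(t)$ for large $t$. Applying this twice gives $\rho(t^2)\le4C^2\rho(t)$.

**$(*)$ implies statements 1 and 2.** This is immediate from (4).

**Each of statements 1, 2 and 3 implies $(*)$.** Statement 1 implies statement 2. Take $G=G_{1/3,1/3}$ and $H=G_{1/6,1/3}$. Both have spectral profile $(\log v)^{-1/3}$. By Lemma 6, both have return probability $\exp(-n^{3/4})$. By Theorem 2,
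$$\widetilde\Lambda_{G,\rho}(e^t)\asymp\Psi_1(t^{-1/3}),\qquad\widetilde\Lambda_{H,\rho}(e^t)\asymp\Psi_2(t^{-1/3}).$$
So statement 2 gives $(*)$. By concavity of $\Psi_p$, both functions of $t$ satisfy the hypotheses of Lemma 6. So statement 3 gives $(*)$ as well.

**$(*)$ implies statement 3.** We use comparison of von Neumann traces, as in [PS, BPS, BS1]. Let $\sigma_\phi$ be the spectral measure of $I-P_\phi$ at $\delta_e$. The measure $\sigma_G=\sigma_\mu$ is supported in $[0,1]$. Put
$$B(\lambda)=\mathbb E(1-e^{-\lambda X})\asymp\Psi_1(\lambda),\qquad J_G(n)=\int e^{-nB(\lambda)}\,d\sigma_G(\lambda).$$
The function $B$ is increasing and concave, with $B(0)=0$. We claim that $(*)$ implies
$$\widetilde\Phi_{G,\rho}\simeq J_G.\tag{23}$$

The measure $\phi=(1-\varepsilon)\delta_e+\varepsilon\,\mathbb E\mu^{(Y)}$ is admissible. Its operator is obtained by applying to $I-P_\mu$ the function
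$$\lambda\mapsto1-\varepsilon\,\mathbb E[1-(1-\lambda)^Y].$$
This function lies between $0$ and $e^{-\varepsilon B(\lambda)/8}$. Hence $\widetilde\Phi_{G,\rho}(n)\le J_G(cn)$.

Now let $\phi$ be any admissible measure. By (7) and $(*)$, we have $\mathcal E_\phi(f)\le C_1B(\mathcal E_\mu(f))$ for all unit vectors $f$. Therefore the spectral projections
$$\mathbf 1_{[0,\lambda]}(I-P_\mu)\quad\text{and}\quad\mathbf 1_{(C_1B(\lambda),\infty)}(I-P_\phi)$$
have ranges meeting only in $0$. They lie in the group von Neumann algebra, whose trace is $A\mapsto\langle A\delta_e,\delta_e\rangle$. By Kaplansky's formula their traces sum to the trace of their join, which is at most $1$. Thus $\sigma_\phi[0,C_1B(\lambda)]\ge\sigma_G[0,\lambda]$ for all $\lambda$, and so
$$\phi^{(2n)}(e)\ge\int(1-C_1B(\lambda))_+^{2n}\,d\sigma_G(\lambda).$$

For $M\ge4C_1$, splitting according to whether $C_1B\le1/2$ gives
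$$e^{-MnB}\le(1-C_1B)_+^{2n}+e^{-Mn/(2C_1)}.$$
All admissible measures give mass at least $1/2$ to one fixed ball. Hence $\phi^{(2n)}(e)\ge\phi^{(2)}(e)^n\ge c^n$, uniformly in $\phi$. For large $M$ it follows that $J_G(Mn)\le2\phi^{(2n)}(e)$. This proves (23).

Finally, let $p_G(t)=\int e^{-t\lambda}\,d\sigma_G(\lambda)$. The same splitting shows that $p_G\simeq\Phi_G$. So if $\Phi_G\simeq\Phi_H$, then $p_G(t)\le Cp_H(ct)$ for all $t\ge0$, with some $c\le1$.

Let $S_n$ be the sum of a Poisson$(n)$ number of independent copies of $X$. Then $\mathbb Ee^{-\lambda S_n}=e^{-nB(\lambda)}$. Using $B(c\lambda)\ge cB(\lambda)$, we get
$$J_G(n)=\mathbb E\,p_G(S_n)\le C\,\mathbb E\,p_H(cS_n)=C\int e^{-nB(c\lambda)}\,d\sigma_H(\lambda)\le CJ_H(cn).$$
Exchanging $G$ and $H$ and applying (23) gives statement 3. ∎

## 6. Proof of Corollary 4

The formulas follow from Theorem 2, (5) and Lemma 6. By Lemma 6, it is enough to compare profiles in items 1–3.

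1. By Theorem 1, $\Phi_G$ does not determine $\widetilde\Phi_{G,\rho_\alpha}$. Conversely, take $a<b<2a/\max(\alpha,1)$. The groups $G_{a,a}$ and $G_{a,b}$ have different spectral profiles. By (3) and (5), both have $\widetilde\Lambda_{G,\rho_\alpha}\asymp\Psi_1((\log v)^{-a})$.

2. The groups $G_{a,a}$ and $G_{a/\alpha,2a/\alpha}$ both have $\widetilde\Lambda_{G,\rho_\alpha}\asymp(\log v)^{-a}$. For $\rho_{\alpha'}$, their exponents of $1/\log v$ are $a\min(\alpha',1)$ and $a\alpha'/\alpha$, up to a factor $\log\log v$ in the first profile when $\alpha'=1$. These exponents differ.

3. By (1) and (6), $\Lambda_\phi\le\Lambda_{1,\phi}\le C\Lambda_{1,G}\asymp\Lambda_G$. Each generator is a product of elements of $\operatorname{supp}\phi$, so telescoping gives $\mathcal E_\mu\le C\mathcal E_\phi$. Hence $\Lambda_\phi\asymp\Lambda_G$. ∎
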